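\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\BoA}{\mathbf{A}}\newcommand{\BoC}{\mathbf{C}}
\newcommand{\BoP}{\mathbf{P}}\newcommand{\BoQ}{\mathbf{Q}}
\newcommand{\BoR}{\mathbf{R}}\newcommand{\BoZ}{\mathbf{Z}}
\newcommand{\BD}{\mathbb{D}}\newcommand{\BL}{\mathbb{L}}\newcommand{\BT}{\mathbb{T}}
\newcommand{\CD}{\mathcal{D}}\newcommand{\CE}{\mathcal{E}}\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}\newcommand{\CL}{\mathcal{L}}\newcommand{\CM}{\mathcal{M}}
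\newcommand{\CO}{\mathcal{O}}\newcommand{\CV}{\mathcal{V}}
\newcommand{\FB}{\mathfrak{B}}\newcommand{\FM}{\mathfrak{M}}\newcommand{\FN}{\mathfrak{N}}
\newcommand{\FU}{\mathfrak{U}}\newcommand{\FX}{\mathfrak{X}}\newcommand{\FY}{\mathfrak{Y}}
\newcommand{\FZ}{\mathfrak{Z}}\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\SA}{\mathscr{A}}\newcommand{\SB}{\mathscr{B}}\newcommand{\SC}{\mathscr{C}}
\newcommand{\SD}{\mathscr{D}}\newcommand{\SH}{\mathscr{H}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hod}{\mathrm{Hod}}\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\Betti}{\mathrm{Betti}}
\newcommand{\JH}{\mathtt{JH}}\newcommand{\pt}{\mathrm{pt}}\newcommand{\rmB}{\mathrm{B}}
\newcommand{\Bun}{\mathfrak{Bun}}\newcommand{\Conn}{\mathfrak{Conn}}
\newcommand{\sfE}{\mathsf{E}}\newcommand{\sfA}{\mathsf{A}}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Perf}{Perf}
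\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\HO}{H}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator*{\colim}{colim}

\title[Nonabelian Hodge isomorphisms for categorified Hall algebras]{Nonabelian Hodge isomorphisms for categorified, K-theoretic and integral Hall algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we lift the nonabelian Hodge isomorphism between the de Rham and Dolbeault cohomological Hall algebras (CoHAs) of a smooth projective curve to their categorifications. We first prove the conjecture of Porta and Sala that the Dolbeault categorified Hall algebra is the associated graded of the de Rham one. We then remove the associated graded: the two monoidal categories have the same image under every $\BoA^1$-invariant localising invariant, although they are not equivalent in positive genus. Their K-theoretic Hall algebras, and the Hall algebras of integral Chow groups, are also isomorphic. Finally, we show that Hennecart's comparison of the Dolbeault, de Rham and Betti relative CoHAs holds with integer coefficients. The comparison theorems hold in every genus and for every connected reductive group. They rest on the identification of the Kodaira--Spencer class of the derived Hodge--Deligne stack with the first Chern class of the determinant of cohomology.
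\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Nonabelian Hodge correspondence and Hall algebras}
Let $C$ be a smooth projective complex curve of genus $g$ and let $G$ be a connected reductive group. Nonabelian Hodge theory \cite{Sim92,Sim94} relates three moduli problems:
\begin{enumerate}
\item semistable $G$-Higgs bundles of degree zero, with derived moduli stack $\FM_G^{\Dol}$;
\item $G$-bundles with connection, with derived moduli stack $\FM_G^{\dR}$;
\item $G$-local systems, with derived moduli stack $\FM_G^{\Betti}$.
\end{enumerate}
Each has a good moduli space $\JH\colon\FM_G^\sharp\to\CM_G^\sharp$. Harmonic metrics give a homeomorphism $\Psi\colon\CM_G^{\dR}\to\CM_G^{\Dol}$, and monodromy gives an analytic isomorphism $\Phi\colon\CM_G^{\dR}\to\CM_G^{\Betti}$. The first two stacks are the fibres over $0$ and $1$ of the Hodge--Deligne stack $\FM_G^{\Hod}\to\BoA^1$ of semistable $\lambda$-connections \cite{Sim97}.

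For $G=\GL_r$, the sum over $r$ of the Borel--Moore homologies of each stack is a cohomological Hall algebra. Sala and Schiffmann conjectured that the Dolbeault and Betti algebras are isomorphic \cite[Conjecture 1.5]{SS20}. The underlying vector spaces were identified by Davison for $g\leq1$ \cite{Dav23}, and by Davison, Hennecart and Schlegel Mejia in general \cite{DHS22}. Hennecart then identified all three algebras, already as complexes of sheaves on the moduli spaces \cite[Theorem 1.8, Corollary 1.9]{Hen23}. His comparison of the de Rham and Dolbeault sides uses purity and a PBW theorem. It is therefore tied to Borel--Moore homology with rational coefficients.

Hall products exist at a much finer level. Porta and Sala \cite{PS23} constructed monoidal structures on the categories
\[
\SH^\sharp\coloneqq\bigoplus_{r\geq0}\Coh(\FM_{\GL_r}^\sharp)
\]
of bounded coherent complexes, and on their $\Gm$-equivariant versions $\SH^{\Hod}_{\Gm}$ and $\SH^{\Dol}_{\Gm}$. Put $\Theta\coloneqq\BoA^1/\Gm$. Restriction to the open and closed points of $\Theta$ gives monoidal functors \cite[Theorem 1.6]{PS23}
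\begin{equation}\label{eq:PS}
\SH^{\Hod}_{\Gm}\otimes_{\Perf(\Theta)}\Perf(\pt)\to\SH^{\dR},\qquad
\SH^{\Hod}_{\Gm}\otimes_{\Perf(\Theta)}\Perf(\rmB\Gm)\to\SH^{\Dol}_{\Gm}.
\end{equation}
Porta and Sala conjectured that both are equivalences \cite[Conjecture 1.7]{PS23}. Hennecart presents his theorem as evidence for this conjecture, and observes that for CoHAs no associated graded is needed \cite[\S1.3.3]{Hen23}.

\begin{question}\label{question}
Are the functors \eqref{eq:PS} equivalences? For which invariants of $\SH^{\dR}$ and $\SH^{\Dol}$, and for which homology theories of the stacks, are the two Hall algebras isomorphic?
\end{question}

We prove the conjecture, and show that localisation and homotopy invariance suffice for an isomorphism.

\subsection{Main results}
For a general group $G$, the role of the Hall product is played by induction from Levi subgroups (\S\ref{subsection:induction}). There is no restriction on the genus.

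\subsubsection{Categorified Hall algebras}
\begin{theorem}[=Theorem \ref{theorem:PS}]\label{theorem:PSintro}
Restriction induces equivalences
\begin{align*}
\Coh(\FM_G^{\Hod}/\Gm)\otimes_{\Perf(\Theta)}\Perf(\pt)&\simeq\Coh(\FM_G^{\dR}),\\
\Coh(\FM_G^{\Hod}/\Gm)\otimes_{\Perf(\Theta)}\Perf(\rmB\Gm)&\simeq\Coh(\FM_G^{\Dol}/\Gm).
\end{align*}
In particular, the functors \eqref{eq:PS} are monoidal equivalences.
\end{theorem}

A \emph{localising invariant} is a functor $\sfE$ from small idempotent-complete $\BoC$-linear stable $\infty$-categories to a stable $\infty$-category which sends exact sequences to fibre sequences. It is \emph{$\BoA^1$-invariant} if it inverts the functors $\SC\to\SC\otimes\Perf(\BoA^1)$. Homotopy K-theory, periodic cyclic homology and Blanc's topological K-theory \cite{Bla16} are examples.

\begin{theorem}[=Theorem \ref{theorem:localising}]\label{theorem:locintro}
For every $\BoA^1$-invariant localising invariant $\sfE$, the restriction maps
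\[
\sfE(\Coh(\FM_G^{\dR}))\longleftarrow\sfE(\Coh(\FM_G^{\Hod}))\longrightarrow\sfE(\Coh(\FM_G^{\Dol}))
\]
are equivalences and commute with induction. If $\sfE$ is lax monoidal, they give a canonical equivalence $\sfE(\SH^{\dR})\simeq\sfE(\SH^{\Dol})$ of $\mathbb{E}_1$-algebras graded by the rank.
\end{theorem}

\subsubsection{K-theoretic and Chow Hall algebras}
\begin{theorem}[=Theorem \ref{theorem:BM}]\label{theorem:BMintro}
For every Borel--Moore theory $\sfA$ (Definition \ref{definition:BM}), there are canonical isomorphisms $\sfA(\FM_G^{\dR})\cong\sfA(\FM_G^{\Dol})$ commuting with induction. In particular, the de Rham and Dolbeault Hall algebras are isomorphic for the algebraic K-theory of coherent sheaves, for integral Chow groups and higher Chow groups, and for algebraic cobordism.
\end{theorem}

For the smooth moduli spaces of coprime rank and degree, the motives of the two sides were identified by Hoskins and Pepin Lehalleur \cite{HPL21}. That result belongs to a line of arguments for smooth families with a contracting $\Gm$-action, going back to Hausel--Thaddeus \cite{HT03} and to Nakajima's appendix to \cite{CBVdB04}. Hall algebras involve strictly semistable objects, where smoothness fails.

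\subsubsection{Relative CoHAs with integer coefficients}
Let $\Bbbk$ be a commutative ring of finite global dimension, for instance $\BoZ$ or any field. Set
\[
\SA_G^\sharp\coloneqq\JH_*\BD\Bbbk_{\FM_G^\sharp}[-(2g-2)\dim G]\in\CD^+(\CM_G^\sharp,\Bbbk).
\]

\begin{theorem}[=Theorem \ref{theorem:reldRDol}+Theorem \ref{theorem:reldRBetti}]\label{theorem:relintro}
There are canonical isomorphisms
\[
\Psi_*\SA_G^{\dR}\cong\SA_G^{\Dol},\qquad\Phi_*\SA_G^{\dR}\cong\SA_G^{\Betti}
\]
commuting with induction. The first is linear over the cohomology ring of the stack of $G$-bundles. For the groups $\GL_r$, they are isomorphisms of relative CoHAs.
\end{theorem}

The case $\Bbbk=\BoQ$, $G=\GL_r$ is the comparison of relative CoHAs in \cite[Theorem 1.8]{Hen23}. Our proof does not use BPS sheaves or the decomposition theorem.

\subsubsection{Limits of the comparison}
The two obvious ways of strengthening Theorems \ref{theorem:locintro} and \ref{theorem:BMintro} both fail.

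\begin{proposition}[=Proposition \ref{proposition:notequivalent}+Proposition \ref{proposition:notBetti}]
Let $g\geq1$. The categories $\SH^{\dR}$ and $\SH^{\Dol}$ are not equivalent, even as $\BoC$-linear triangulated categories. For $K_0$ and for Chow groups, the Betti and Dolbeault Hall algebras are not isomorphic as groups graded by the rank.
\end{proposition}

\subsubsection{The Hodge--Deligne moduli stack}
Connections form a twisted cotangent bundle of the stack of bundles, the twist being the determinant of cohomology $\CL$ \cite{Fal93,BZF04}. We deduce that the Kodaira--Spencer class of $\FM_G^{\Hod}\to\BoA^1$ is $\pm c_1(\CL)$. By semistability, a power of $\CL$ is trivial locally on the good moduli space. Hence $\partial/\partial\lambda$ lifts locally to an algebraic vector field on the derived stack. This is an algebraic and derived counterpart of the local product structure that Simpson obtained from harmonic theory \cite[\S9]{Sim97}.

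The analytic flows of such vector fields give the first isomorphism of Theorem \ref{theorem:relintro}. Along the attracting loci of the $\Gm$-action, the flows of homogeneous lifts are polynomial. This gives the following statement, from which Theorems \ref{theorem:PSintro}--\ref{theorem:BMintro} are deduced.

\begin{theorem}[$\subset$ Theorem \ref{theorem:product}]
The space $\CM_G^{\Hod}$ has a finite $\Gm$-stable stratification such that the formal completion of the derived stack $\FM_G^{\Hod}$ along each stratum is equivariantly a constant family over $\BoA^1$.
\end{theorem}

\subsubsection{Non-zero degree}
The de Rham--Dolbeault comparisons of Theorems \ref{theorem:PSintro}--\ref{theorem:BMintro} hold for every slope. This is proved in Appendix \ref{section:degree}.

\subsection{Further questions}
The product decompositions along the strata depend on choices, and we do not show that they can be chosen compatibly with induction. The comparison maps in the theorems above do not depend on these choices. We also do not treat the Betti side in topological K-theory, where we expect the Hall algebra to agree with the other two.

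\subsection{Conventions and notations}
\begin{enumerate}[$\bullet$]
\item Stacks, fibre products and functors are derived. Quotient stacks are written $X/G$, and $\BT$, $\BL$ are the tangent and cotangent complexes.
\item $\Coh$ is the $\infty$-category of bounded coherent complexes. Hall algebras are direct sums over the rank, so \eqref{eq:PS} is understood rank by rank. Tensor products of small categories are idempotent-completed.
\item For $\FX\to\BoA^1$ and $c\in\BoC$, the inclusion of the fibre is $\imath_c\colon\FX_c\to\FX$. It is quasi-smooth, so $\imath_c^*$ preserves $\Coh$.
\item A function $h$ on a $\Gm$-scheme has weight $w$ if $h(tx)=t^wh(x)$. The coordinate $\lambda$ of $\BoA^1$ has weight $1$.
\item Sheaves of $\Bbbk$-modules are taken in the classical topology, and $\BD\Bbbk$ is the dualising complex.
\end{enumerate}

\section{$\lambda$-connections and Hall induction}

\subsection{The derived moduli stack}
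Let $H$ be a linear algebraic group. Let $\Bun_H$ be the smooth stack of $H$-bundles on $C$ and $\CE$ the universal bundle. We write $\pi$ for any projection along $C$. The Atiyah class of $\CE$ in the direction of $C$ is a morphism of perfect complexes on $\Bun_H$,
\[
a\colon\CO\to\CV[1],\qquad\CV\coloneqq\pi_*(\ad\CE\otimes\Omega^1_C).
\]
Let $\Conn_H\to\BoA^1$ be the derived stack of $H$-bundles with $\lambda$-connection, that is, of maps from the Deligne shape of $C$ to $\rmB H$ \cite{Sim97,PS23}. On a curve there is no integrability condition, and a $\lambda$-connection is a null-homotopy of $\lambda a$ (compare \cite[\S10]{AG15}). Thus the forgetful map $f\colon\Conn_H\to\Bun_H$ is the total space of $\fib(a)$, and $\lambda$ is induced by $\fib(a)\to\CO$. We have
\begin{equation}\label{eq:tangent}
\BT_{\Conn_H/\BoA^1}=\pi_*\bigl(\ad\CE\xrightarrow{\nabla}\ad\CE\otimes\Omega^1_C\bigr)[1].
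\end{equation}
The stupid filtration of this de Rham complex gives the transitivity triangle
\begin{equation}\label{eq:triangle}
f^*\CV\to\BT_{\Conn_H/\BoA^1}\to f^*\BT_{\Bun_H}.
\end{equation}
The group $\Gm$ acts by $t\cdot(E,\lambda,\nabla)=(E,t\lambda,t\nabla)$.

\subsection{The semistable locus and the good moduli space}
Fix a faithful representation $V$ of $G$ and a point $x_0\in C$. A $\lambda$-connection on a $G$-bundle $E$ is \emph{semistable of degree zero} if the induced $\lambda$-connection on the vector bundle $E_V$ is. The same then holds for every representation, by the tensor product theorem \cite[\S3]{Sim92}. The condition is automatic for $\lambda\neq0$. It defines the open substack $\FM_G^{\Hod}\subset\Conn_G$.

Adding a frame at $x_0$ gives $\FM_G^{\Hod}=\BoR_G/G$, where $G\times\Gm$ acts on $\BoR_G$. Let $R_G$ be the classical truncation of $\BoR_G$. We use the following results of Simpson.

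\begin{theorem}[{\cite{Sim94}, \cite[\S\S4, 10]{Sim97}}]\label{theorem:Simpson}\leavevmode
\begin{enumerate}
\item $R_G$ is a quasi-projective scheme with a good quotient $\CM_G^{\Hod}$ by $G$. This quotient is quasi-projective and has a $\Gm$-linearised ample line bundle.
\item For every $x\in\CM_G^{\Hod}$, the limit $\lim_{t\to0}tx$ exists in $\CM_G^{\Hod}$.
\item A framed harmonic $G$-bundle $(E,\partial,\bar\partial,\theta,\bar\theta)$ defines a holomorphic \emph{preferred section}
\[
\sigma\colon\BoC\to R_G,\qquad\sigma(\lambda)=(\bar\partial+\lambda\bar\theta,\ \lambda\partial+\theta),
\]
whose values have closed $G$-orbits. The images of these sections define a homeomorphism
\[
(\rho,\lambda)\colon\CM_G^{\Hod}\to\CM_G^{\Dol}\times\BoC,
\]
functorial in $G$, with $\rho\imath_0=\id$ and $\rho\imath_1=\Psi$.
\end{enumerate}
\end{theorem}
The linearisation in (1) comes from the action of $\Gm$ on the polarised Quot scheme used in the construction.

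\subsection{The induction diagram}\label{subsection:induction}
Let $P\subset G$ be a parabolic subgroup with Levi factor $L$, and let $\FM_P^{\Hod}\subset\Conn_P$ be the preimage of $\FM_L^{\Hod}$. The representation $V$ has a $P$-stable filtration whose associated graded is a faithful representation of $L$. Extensions of semistable objects of degree zero are semistable, so we have a diagram over $\BoA^1$
\begin{equation}\label{eq:induction}
\FM_L^{\Hod}\xleftarrow{\ q\ }\FM_P^{\Hod}\xrightarrow{\ p\ }\FM_G^{\Hod}.
\end{equation}

\begin{lemma}
The morphism $q$ is quasi-smooth and $p$ is projective.
\end{lemma}
\begin{proof}
The tangent complex of $q$ is \eqref{eq:tangent} with the adjoint representation replaced by the nilradical of $\operatorname{Lie}P$. It has amplitude $[-1,1]$.

Consider a $\nabla$-stable reduction to $P$ of a semistable $(E,\nabla)$. It lies in $\FM_P^{\Hod}$ if and only if all characters of $P$ have degree zero on it. Indeed, the graded pieces of $E_V$ then have degree zero, and so are semistable. This condition is open and closed. Now embed $G/P$ in $\BoP(W)$ for a representation $W$. Such a reduction is given by a $\nabla$-stable line subbundle of $E_W$ of degree zero satisfying the equations of $G/P$. By semistability, every $\nabla$-stable subsheaf of $E_W$ of degree zero is a subbundle. Hence the truncation of $\FM_P^{\Hod}$ is closed in a relative Quot scheme.
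\end{proof}

We call $p_*q^*$ \emph{induction}. For $L=\GL_r\times\GL_s$, there is also a quasi-smooth morphism
\[
\delta\colon\FM_L^{\Hod}=\FM_{\GL_r}^{\Hod}\times_{\BoA^1}\FM_{\GL_s}^{\Hod}\to\FM_{\GL_r}^{\Hod}\times\FM_{\GL_s}^{\Hod},
\]
and the Hall product is $p_*q^*\delta^*(-\boxtimes-)$. The fibres of \eqref{eq:induction} over $0$ and $1$ are the Dolbeault and de Rham induction diagrams. By base change, $\imath_c^*$ commutes with induction. The higher coherences of the Hall product come from the relative Waldhausen construction \cite{PS23}. This also commutes with base change, so $\imath_0^*\colon\SH^{\Hod}\to\SH^{\Dol}$ and $\imath_1^*\colon\SH^{\Hod}\to\SH^{\dR}$ are monoidal.

\section{Structure of the Hodge moduli stack}\label{section:structure}
From now on we write $\FM,\CM,\BoR,R$ for $\FM_G^{\Hod},\CM_G^{\Hod},\BoR_G,R_G$ when $G$ is fixed.

\subsection{The Kodaira--Spencer class}
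The trace form $b$ of $V$ is a nondegenerate invariant form on $\Fg=\operatorname{Lie}G$. With Serre duality, it identifies $\CV$ with $\BL_{\Bun_G}$. Let $a^\flat\in\HO^1(\Bun_G,\BL_{\Bun_G})$ correspond to $a$. Choose a square root $K^{1/2}$ of $\Omega^1_C$ and put
\[
\CL\coloneqq\det\pi_*(\CE_V\otimes K^{1/2}).
\]
Chern classes in this section are taken in Hodge cohomology. The next lemma is a form of the known description of connections as a twisted cotangent bundle \cite{Fal93,BZF04}.

\begin{lemma}\label{lemma:GRR}
On every finite type open substack $\FB\subset\Bun_G$, we have $a^\flat=\pm c_1(\CL)$.
\end{lemma}
\begin{proof}
The Atiyah class of $\CE$ on $\FB\times C$ is $a'+a$, where $a'$ is the component along $\FB$. This component is adjoint to the isomorphism $\BT_\FB\cong\pi_*\ad\CE[1]$. Hence $a^\flat=\pm\int_Cb(a',a)$. Up to sign, $b(a',a)$ is the mixed component of $\ch_2(\CE_V)=\frac12b(a'+a,a'+a)$. Therefore $a^\flat=\pm\int_C\ch_2(\CE_V)$.

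It remains to prove $\int_C\ch_2(\CE_V)=c_1(\CL)$. For a family over a smooth quasi-projective variety, this is the Grothendieck--Riemann--Roch formula, since $\ch(K^{1/2})\operatorname{td}(C)=1$. We reduce to that case. Both classes are pulled back from $\Bun_{\GL(V)}$, so we may suppose that $\FB$ is the quotient of a smooth open subset of a Quot scheme by a general linear group. There is then a vector bundle $W\to\FB$ with a quasi-projective open subscheme $W^\circ$ whose complement has codimension at least $2$ \cite{EG98}. The maps
\[
\HO^1(\FB,\BL_\FB)\to\HO^1(W,\BL_W)\to\HO^1(W^\circ,\Omega^1_{W^\circ})
\]
are injective. The first is split by the zero section. For the second, $W$ is smooth and $\BL_W$ is locally a complex of vector bundles in degrees $0$ and $1$, so its local cohomology along $W\smallsetminus W^\circ$ vanishes in degrees $\leq1$.
\end{proof}

The \emph{Kodaira--Spencer class} $\kappa\in\HO^1(\FM,\BT_{\FM/\BoA^1})$ is the boundary map of the triangle
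\[
\BT_{\FM/\BoA^1}\to\BT_\FM\xrightarrow{d\lambda}\CO_\FM.
\]
The form $b$, the wedge product and integration over $C$ define a pairing on \eqref{eq:tangent}, hence a morphism
\[
\omega\colon\BT_{\FM/\BoA^1}\to\BL_{\FM/\BoA^1}.
\]
The pairing respects the stupid filtration and induces Serre duality between the outer terms of \eqref{eq:triangle}. So $\omega$ is an isomorphism, and its restriction to $f^*\CV\cong f^*\BL_{\Bun_G}$ is, up to sign, the pullback of differential forms along $f$.

\begin{proposition}\label{proposition:KS}
We have $\omega(\kappa)=\pm c_1(f^*\CL)$ in $\HO^1(\FM,\BL_{\FM/\BoA^1})$.
\end{proposition}
\begin{proof}
Since $\FM$ is open in the total space of $\fib(a)$, the triangle $f^*\CV\to\BT_{\FM/\Bun_G}\to\CO_\FM$ has boundary map $f^*a$. It maps to the triangle defining $\kappa$, by the identity on $\CO_\FM$. So $\kappa$ is the image of $f^*a$ under the first arrow of \eqref{eq:triangle}, and $\pm\omega(\kappa)$ is the pullback of $a^\flat$. As $\FM$ is of finite type, Lemma \ref{lemma:GRR} applies.
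\end{proof}

\subsection{Invariant vector fields}
Let $U\subset\CM$ be an affine open subset, with preimages $\FU$, $\BoR_U$ and $R_U$. The derived scheme $\BoR_U$ is affine and $G$ is reductive, so the functor of global sections on $\FU=\BoR_U/G$ is $t$-exact. In particular $\HO^1(\FU,\Fg\otimes\CO)=0$. The triangle of equivariant complexes
\[
\Fg\otimes\CO\to\BT_{\BoR_U}\to\BT_\FU
\]
then shows that every vector field on $\FU$ lifts to a $G$-invariant vector field on $\BoR_U$. The latter induces one on $R_U$.

\begin{proposition}\label{proposition:lift}
There is a $G$-invariant vector field $\xi$ on $\BoR_U$ with $\xi(\lambda)=1$.
\end{proposition}
\begin{proof}
We must show that $\kappa|_\FU=0$. The $\CO(U)$-module $\HO^1(\FU,\BT_{\FU/\BoA^1})$ is compatible with localisation on $U$. It is therefore enough to work near the image of a point $y\in R_U$ with closed orbit. The stabiliser $H$ of $y$ is reductive, and is the automorphism group of the corresponding object $(E,\nabla)$.

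A cocharacter of $H$ splits $E_V$ into weight spaces $E_n$ preserved by $\nabla$. Being direct summands of a semistable object of degree zero, they have degree zero. The cocharacter thus acts on the fibre $\CL_y$ with weight
\[
\sum_nn\,\chi(E_n\otimes K^{1/2})=\sum_nn\deg E_n=0.
\]
So the identity component of $H$ acts trivially on $\CL_y$, and $H$ acts trivially on $\CL_y^{\otimes N}$ for some $N\geq1$. By $t$-exactness, a nonzero vector of this line extends from the closed substack $\rmB H$ to a section of $f^*\CL^{\otimes N}$ on $\FU$. The image in $U$ of its zero locus is closed and does not contain the image of $y$. Over the complement, $f^*\CL^{\otimes N}$ is trivial, and $\kappa$ vanishes by Proposition \ref{proposition:KS}.
\end{proof}

The following complement is only needed in \S\ref{subsection:dRDol}.

\begin{lemma}\label{lemma:span}
Let $y\in R_U$ have closed orbit and stabiliser $H$. Every $H$-invariant Zariski tangent vector to $R$ at $y$ is the value of a $G$-invariant vector field on $R_U$.
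\end{lemma}
\begin{proof}
Put $c=\lambda(y)$. After subtracting a multiple of $\xi$, we may assume that the vector is tangent to $R_c$. The exact sequence
\[
\Fg\to T_yR_c\to N\to0,\qquad N\coloneqq\HO^0(\BT_{\FM/\BoA^1}|_y),
\]
stays exact on $H$-invariants. An element of $\Fg^H$ defines an equivariant map $Gy\to\Fg$. It extends equivariantly to $R_U$, and the infinitesimal action turns the extension into an invariant vector field. It remains to realise a given $v\in N^H$ by a section of $\BT_{\FU/\BoA^1}$.

The vector $\omega(v)\in(N^*)^H$ defines an invariant section of the conormal sheaf of $Gy$ in $R_c$. By reductivity, it lifts to an invariant function $h\in\CO(U)=\HO^0(\FU,\CO)$ vanishing on $Gy$. The section $\omega^{-1}(dh)$ has value $v$ at $y$.
\end{proof}

\subsection{Formal product decompositions}
\begin{lemma}\label{lemma:cover}
There is a cover of $\CM$ by $\Gm$-stable affine open subsets $U_1,\dots,U_n$ with the following property. The subset
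\[
Z_j\coloneqq U_j\smallsetminus(U_1\cup\dots\cup U_{j-1})
\]
is the zero set in $U_j$ of homogeneous functions of weights $\leq0$, and every function of negative weight on $U_j$ vanishes on it.
\end{lemma}
\begin{proof}
By Theorem \ref{theorem:Simpson}(1), $\CM$ embeds equivariantly in a projective space with a linear $\Gm$-action. Choose eigenforms $s_1,\dots,s_n$ of a common degree whose zero set in the closure $\overline{\CM}$ is $\overline{\CM}\smallsetminus\CM$. The sets $U_j=\{s_j\neq0\}$ are affine and cover $\CM$. Order them so that $s_k/s_j$ has weight $\leq0$ for $k\leq j$. Then $Z_j$ is the zero set of the $s_k/s_j$ with $k<j$.

Let $x\in Z_j$. By Theorem \ref{theorem:Simpson}(2), $x'=\lim_{t\to0}tx$ exists and lies in some $U_k$. Then $x\in U_k$, so $k\geq j$. The function $s_j/s_k$ on $U_k$ has weight $\leq0$ and is nonzero at $x$, so it is nonzero at $x'$. Hence $x'\in U_j$. If $h\in\CO(U_j)$ has weight $w<0$, then $h(tx)=t^wh(x)$ has a limit as $t\to0$, which forces $h(x)=0$.
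\end{proof}

We fix such a cover, and put $Y_j\coloneqq U_1\cup\dots\cup U_j$. Let $\FU_j$ and $\FY_j$ be the open substacks of $\FM$ over $U_j$ and $Y_j$, and let $\FZ_j$ be the reduced preimage of $Z_j$. Thus $\FZ_j$ is closed in $\FY_j$, with complement $\FY_{j-1}$, and is contained in $\FU_j$. Let $\widehat\FU_j$ be the formal completion of $\FU_j$ along $\FZ_j$. We regard it as a functor on derived affine schemes with bounded structure sheaf.

\begin{theorem}\label{theorem:product}
For each $j$, there are $\Gm$-equivariant isomorphisms over $\BoA^1$
\[
\widehat\FU_j\cong\widehat\FU_{j,0}\times\BoA^1,\qquad\FZ_j\cong\FZ_{j,0}\times\BoA^1.
\]
\end{theorem}
\begin{proof}
The second isomorphism follows from the first by passing to reduced substacks. We drop the index $j$.

The group $G\times\Gm$ is reductive. By attaching cells equivariantly, we can therefore write $\BoR_U=\Spec A$ for an equivariant commutative dg-algebra $A$ whose underlying graded algebra is freely generated over $\BoC[\lambda]$ by one finite-dimensional representation in each degree $\leq0$. Each $A^i$ is a finite free module over the polynomial ring $A^0$.

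The vector field of Proposition \ref{proposition:lift} is represented by a $G$-invariant derivation $\xi$ of $A$ of degree zero which commutes with $d$. It satisfies $\xi(\lambda)=1+dh$ for some invariant $h\in A^{-1}$. Subtracting $[d,h\,\partial/\partial\lambda]$, we obtain $\xi(\lambda)=1$. We then replace $\xi$ by its homogeneous component which lowers weights by one. This keeps the preceding properties.

The algebra $B\coloneqq(A^0)^G$ surjects onto $\CO(U)$. Let $J\subset B$ be generated by all elements of negative weight and by homogeneous lifts of the equations in Lemma \ref{lemma:cover}. By that lemma, the zero set of $J$ in $U$ is $Z$. The generators of $J$ have weights $\leq0$, so $\xi$ sends them to elements of negative weight. Hence $\xi(J)\subset J$, and $\xi$ acts on the dg-algebras
\[
A_m\coloneqq A/J^mA,\qquad m\geq1.
\]

We claim that $\xi$ is locally nilpotent on $A_m$. By Hilbert's finiteness theorem, each $G$-isotypic component of $A^i_m$ is a finite graded $B$-module. It is killed by $J^m$, so it has a finite filtration by finite graded $B/J$-modules. Since $B/J$ has no negative weights, the weights of this component are bounded below. The derivation $\xi$ preserves the component and lowers weights, which proves the claim.

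A locally nilpotent derivation with $\xi(\lambda)=1$ gives $A_m=\ker(\xi)[\lambda]$, by Taylor's formula. Equivalently, the map
\[
A_m\to(A_m/\lambda)\otimes\BoC[\lambda],\qquad\alpha\mapsto\sum_{k\geq0}\overline{\xi^k\alpha}\otimes\frac{\lambda^k}{k!},
\]
is an isomorphism of dg-algebras over $\BoC[\lambda]$. It is $G\times\Gm$-equivariant and compatible with the transition maps in $m$.

The formal completion of the classical Noetherian scheme $\Spec A^0$ along $J$ is $\colim_m\Spec(A^0/J^mA^0)$, also in derived geometry \cite[\S6.8]{GR14}. Since $A$ is a bounded above complex of free $A^0$-modules, base change shows that the completion of $\BoR_U$ is $\colim_m\Spec A_m$. Taking the colimit of the isomorphisms above and dividing by $G$ proves the theorem.
\end{proof}

\section{Categorified Hall algebras}

\subsection{The conjecture of Porta and Sala}
\begin{theorem}\label{theorem:PS}
Let $u\colon S\to\Theta$ be the inclusion of the open point $\pt$ or of the closed point $\rmB\Gm$. Put $\FX=\FM/\Gm$, and let $v\colon\FX_S\to\FX$ be the base change of $u$. Then $v^*$ induces an equivalence
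\[
\Coh(\FX)\otimes_{\Perf(\Theta)}\Perf(S)\to\Coh(\FX_S).
\]
Moreover, the image of $v^*$ generates $\Coh(\FX_S)$ under shifts and cones alone.
\end{theorem}
\begin{proof}
We first prove full faithfulness. The morphism $u$ is affine. Hence the Ind-completion of the source is the category of $u_*\CO$-modules in $\Ind\Coh(\FX)$. It is compactly generated by the free modules on objects of $\Coh(\FX)$. The morphisms between the free modules on $\CF$ and $\CF'$ are
\[
\RHom_{\Ind\Coh(\FX)}(\CF,\CF'\otimes u_*\CO).
\]
This complex can be computed in $\QCoh(\FX)$. For the closed point, this is because $u_*\CO$ is perfect. For the open point, $u_*\CO$ is a filtered colimit of line bundles, and $\RHom_{\QCoh}(\CF,-)$ commutes with uniformly bounded below filtered colimits. By the projection formula, the complex is $\RHom(\CF,v_*v^*\CF')=\RHom(v^*\CF,v^*\CF')$, as required.

Let $\SD\subset\Coh(\FX_S)$ be the full subcategory generated by the image of $v^*$ under shifts and cones. We show that it is the whole category. For the open point, this holds because coherent sheaves extend from an open substack.

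Let $S=\rmB\Gm$. All sheaves below are $\Gm$-equivariant. Put $T_j\coloneqq\CM\smallsetminus Y_{j-1}$. We prove by descending induction on $j$ that $\SD$ contains every object $\CF$ supported over $T_j$. The case $j=n+1$ is trivial, and the case $j=1$ is the claim.

Using truncations and the powers of an ideal, we may suppose that $\CF$ is a coherent sheaf on the reduced preimage of $T_j$ in $\FM_0$. Its restriction over $Y_j$ is a sheaf on $\FZ_{j,0}$. Pull this sheaf back to $\FZ_j\cong\FZ_{j,0}\times\BoA^1$, extend it coherently to the closure of $\FZ_j$, and push it forward to $\FM$. We obtain a sheaf $\widetilde\CF$ such that $\imath_0^*\widetilde\CF\cong\CF$ over $Y_j$.

The sheaf $\CH^{-1}(\imath_0^*\widetilde\CF)$ is then supported over $T_{j+1}$, so it lies in $\SD$. Hence so does $\CF'\coloneqq\CH^0(\imath_0^*\widetilde\CF)$. The graph of the isomorphism $\CF\cong\CF'$ over $Y_j$ extends to a coherent subsheaf $\CF''\subset\CF\oplus\CF'$. The kernels and cokernels of its two projections are supported over $T_{j+1}$. It follows that $\CF''\in\SD$, and then that $\CF\in\SD$.
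\end{proof}

\subsection{Localising invariants}
A subscript $Z_j$ denotes the full subcategory of objects supported over $Z_j$. We use two results on ind-coherent sheaves.
\begin{enumerate}[(a)]
\item For a quasi-compact stack $\FX$ of finite type with affine stabilisers, $\IndCoh(\FX)$ is compactly generated with compact objects $\Coh(\FX)$, and $\IndCoh(\FX\times\BoA^1)=\IndCoh(\FX)\otimes\QCoh(\BoA^1)$ \cite[\S\S3.3, 4.2]{DG13}.
\item The $!$-pullback identifies ind-coherent sheaves supported on a closed subset with ind-coherent sheaves on the formal completion. This is \cite[\S7.4]{GR14} for schemes, and follows for stacks by smooth descent.
\end{enumerate}
Tensoring with the Koszul complex of equations of $Z_j$, we see from (a) that $\IndCoh_{Z_j}(\FU_j)$ is compactly generated with compact objects $\Coh_{Z_j}(\FU_j)$. It is the kernel of the localisation $\IndCoh(\FY_j)\to\IndCoh(\FY_{j-1})$. We therefore have an exact sequence
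\begin{equation}\label{eq:localisation}
\Coh_{Z_j}(\FU_j)\to\Coh(\FY_j)\to\Coh(\FY_{j-1}).
\end{equation}
The same holds on each fibre, and $\imath_c^*$ is a morphism of exact sequences.

\begin{lemma}\label{lemma:pieces}
Put $\SC_j\coloneqq\Coh_{Z_j}(\FU_{j,0})$. There are equivalences
\[
\Coh_{Z_j}(\FU_j)\simeq\SC_j\otimes\Perf(\BoA^1),\qquad\Coh_{Z_j}(\FU_{j,c})\simeq\SC_j\quad(c\in\BoC),
\]
under which $\imath_c^*$ is induced by the fibre functor $\Perf(\BoA^1)\to\Perf(\pt)$ at $c$.
\end{lemma}
\begin{proof}
By Theorem \ref{theorem:product}, the completions of $\FU_j$ along $\FZ_j$ and of $\FU_{j,0}\times\BoA^1$ along $\FZ_{j,0}\times\BoA^1$ are isomorphic over $\BoA^1$. By (b), the two categories of ind-coherent sheaves with support are equivalent, and so are their analogues on the fibres. These equivalences commute with $\imath_c^!\cong\imath_c^*[-1]$. Now apply (a) and take compact objects.
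\end{proof}

Thus $\Coh(\FM_G^{\dR})$ and $\Coh(\FM_G^{\Dol})$ are iterated extensions of the same categories $\SC_1,\dots,\SC_n$.

\begin{theorem}\label{theorem:localising}
Let $\sfE$ be an $\BoA^1$-invariant localising invariant. For every $c\in\BoC$, the map
\[
\sfE(\imath_c^*)\colon\sfE(\Coh(\FM))\to\sfE(\Coh(\FM_c))
\]
is an equivalence commuting with induction. If $\sfE$ is lax monoidal, then $\sfE(\SH^{\dR})\simeq\sfE(\SH^{\Hod})\simeq\sfE(\SH^{\Dol})$ as graded $\mathbb{E}_1$-algebras.
\end{theorem}
\begin{proof}
The fibre functor $\SC_j\otimes\Perf(\BoA^1)\to\SC_j$ is a retraction of a functor inverted by $\sfE$, so $\sfE$ inverts it too. By Lemma \ref{lemma:pieces}, the sequences \eqref{eq:localisation} and induction on $j$, the map $\sfE(\Coh(\FY_j))\to\sfE(\Coh(\FY_{j,c}))$ is an equivalence for all $j$. Take $j=n$. The compatibilities follow from those of $\imath_c^*$ recalled in \S\ref{subsection:induction}.
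\end{proof}

\section{Nonabelian Hodge isomorphisms}

\subsection{Borel--Moore theories}
In this subsection, stacks are quotients of quasi-projective derived schemes by linearised actions of linear algebraic groups.

\begin{definition}\label{definition:BM}
A \emph{Borel--Moore theory} assigns to each stack $\FX$ a graded abelian group $\sfA(\FX)$. It has functorial projective pushforwards, functorial quasi-smooth pullbacks, and associative unital external products commuting with both. We require the following.
\begin{enumerate}
\item Pushforwards and pullbacks commute in Cartesian squares.
\item A closed immersion and its open complement give a long exact sequence, compatible with quasi-smooth pullbacks.
\item The pullback $\sfA(\FX)\to\sfA(\FX\times\BoA^1)$ is an isomorphism.
\end{enumerate}
\end{definition}

One example is the higher K-theory of coherent sheaves \cite{Tho87,Kha22}. Others are given by oriented motivic ring spectra, among them integral higher Chow groups and algebraic cobordism \cite{EG98,Kha19,KR24}. Induction and Hall products on $\sfA$ are defined by the formulas of \S\ref{subsection:induction}.

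\begin{theorem}\label{theorem:BM}
For every $c\in\BoC$, the pullback $\imath_c^*\colon\sfA(\FM)\to\sfA(\FM_c)$ is an isomorphism commuting with induction. In particular, there is a canonical isomorphism of algebras
\[
\bigoplus_{r\geq0}\sfA(\FM_{\GL_r}^{\dR})\cong\bigoplus_{r\geq0}\sfA(\FM_{\GL_r}^{\Dol}).
\]
\end{theorem}
\begin{proof}
On $\FZ_j\cong\FZ_{j,0}\times\BoA^1$, the map $\imath_c^*$ is a retraction of the isomorphism in (3), so it is an isomorphism. By (2) and the five lemma, it is an isomorphism on $\FY_1,\dots,\FY_n=\FM$ successively. It commutes with induction by (1) and functoriality. It also respects Hall products, since the restriction of $\delta$ to the fibre over $c$ is $\imath_c\times\imath_c$.
\end{proof}

\subsection{Relative CoHAs: de Rham and Dolbeault}\label{subsection:dRDol}
We define $\SA_G^{\Hod}$ by the same formula as the other $\SA_G^\sharp$. Let $\nu\colon\CM_L^\sharp\to\CM_G^\sharp$ be induced by $L\subset G$. We have $\JH\circ p=\nu\circ\JH\circ q$ on points, since an object with a parabolic reduction degenerates to its associated graded. The morphism $q$ has virtual dimension $e=(g-1)(\dim G-\dim L)$. Its Gysin map \cite{Kha19} and the proper pushforward,
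\[
\BD\Bbbk_{\FM_L^\sharp}\to q_*\BD\Bbbk_{\FM_P^\sharp}[-2e],\qquad p_*\BD\Bbbk_{\FM_P^\sharp}\to\BD\Bbbk_{\FM_G^\sharp},
\]
give the induction map $m^\sharp\colon\nu_*\SA_L^\sharp\to\SA_G^\sharp$. By base change, $\imath_0^!$ and $\imath_1^!$ send $(\SA^{\Hod},m^{\Hod})$ to $(\SA^{\Dol},m^{\Dol})$ and $(\SA^{\dR},m^{\dR})$.

\begin{lemma}\label{lemma:constant}
The cohomology sheaves of $\SA_G^{\Hod}$ are locally constant on the fibres of $\rho$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a preferred section, let $c\in\BoC$, and let $H$ be the stabiliser of $y=\sigma(c)$. An element of $H$ is a smooth automorphism of $E$ whose action on $E_V$ commutes with $D''+cD'$, where $D''=\bar\partial+\theta$ and $D'=\partial+\bar\theta$. By the K\"ahler identities for harmonic bundles \cite[\S2]{Sim92}, the Laplacian of $D''+cD'$ is $1+|c|^2$ times that of $D''$. So this condition does not depend on $c$, and $\sigma$ takes values in $R^H$. It is enough to show that the pullback of $\SA_G^{\Hod}$ to $R^H$ is constant near $y$.

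By Lemma \ref{lemma:span}, there are invariant vector fields $\xi_1,\dots,\xi_k$ near $Gy$ whose values form a basis of $(T_yR)^H=T_y(R^H)$. Let $\phi(t,z)$ be the result of applying their holomorphic flows successively to $z$, for times $t=(t_1,\dots,t_k)$. The map $t\mapsto\phi(t,y)$ takes values in $R^H$, and its differential at $0$ is an isomorphism onto the Zariski tangent space. The germ $(R^H,y)$ embeds in that tangent space. By the inverse function theorem, the map is therefore a homeomorphism from a neighbourhood of $0\in\BoC^k$ onto a neighbourhood of $y$ in $R^H$.

The map $\widetilde\phi(t,z)=(t,\phi(t,z))$ is a $G$-equivariant isomorphism between two invariant open neighbourhoods of $\{0\}\times Gy$ in $\BoC^k\times R$. We may take both to be saturated, that is, preimages of open subsets of $\BoC^k\times\CM$. Indeed, the quotient map sends invariant closed sets to closed sets in the classical topology \cite{Nee85}, so every invariant neighbourhood of a closed orbit contains a saturated one. Choose a saturated neighbourhood in the target, and then a saturated neighbourhood in its preimage. The image of the latter is open and contains the closure of each of its orbits, so it is saturated.

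Two points have the same image in the quotient exactly when their orbit closures meet. Hence $\widetilde\phi$ descends to a homeomorphism $(t,x)\mapsto(t,\bar\phi(t,x))$ between open subsets of $\BoC^k\times\CM$. Up to a shift, $\pr_2^*\SA_G^{\Hod}$ is the direct image of the dualising complex of $(\BoC^k\times R)/G$, so it is preserved by this homeomorphism. Thus $\bar\phi^*\SA_G^{\Hod}\cong\pr_2^*\SA_G^{\Hod}$. Restricting to the slice on which $x$ is the image of $y$ proves the claim.
\end{proof}

The deduction of the next theorem from the lemma follows the argument of \cite[Lemma 2.7 and \S6.3]{Hen23}.

\begin{theorem}\label{theorem:reldRDol}
There are canonical $\HO^*(\Bun_G,\Bbbk)$-linear isomorphisms $\Psi_*\SA_G^{\dR}\cong\SA_G^{\Dol}$ commuting with induction and, for general linear groups, with the Hall product.
\end{theorem}
\begin{proof}
The map $\rho$ is a trivial fibration with fibre $\BoC$. Hence $\rho^!=\rho^*[2]$ is fully faithful on $\CD^+$, and its image consists of the complexes whose cohomology sheaves are locally constant on the fibres \cite[Proposition 2.7.8]{KS90}. By Lemma \ref{lemma:constant}, we have a canonical isomorphism
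\[
\SA_G^{\Hod}\cong\rho^!\SB_G,\qquad\SB_G\coloneqq\rho_*\SA_G^{\Hod}[-2].
\]
Applying $\imath_0^!$ and $\imath_1^!$ gives $\SA_G^{\Dol}\cong\SB_G\cong\Psi_*\SA_G^{\dR}$.

The trivialisation of Theorem \ref{theorem:Simpson}(3) is functorial in the group, so $\nu_*\rho^!\SB_L\cong\rho^!\nu_*\SB_L$. By full faithfulness, $m^{\Hod}=\rho^!(m)$ for a unique $m\colon\nu_*\SB_L\to\SB_G$. Both $m^{\Dol}$ and $m^{\dR}$ are then identified with $m$.

The same reasoning applies to the cap product $\SA_G^{\Hod}\to\SA_G^{\Hod}[i]$ with a class in $\HO^i(\Bun_G,\Bbbk)$. It also applies to the external product
\[
\delta^!(\SA^{\Hod}_{\GL_r}\boxtimes\SA^{\Hod}_{\GL_s})\to\SA^{\Hod}_{\GL_r\times\GL_s},
\]
whose source is $\rho^!(\SB_{\GL_r}\boxtimes\SB_{\GL_s})$. The Hall product is the external product followed by induction.
\end{proof}

\subsection{Relative CoHAs: de Rham and Betti}
As in \cite[Theorem 7.2]{Hen23}, this side comes from the derived Riemann--Hilbert correspondence. For a linear algebraic group $H$, it identifies the analytifications of the derived stacks of $H$-connections and of $H$-local systems, naturally in $H$ \cite{Por17,HP18}.

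\begin{theorem}\label{theorem:reldRBetti}
There are canonical isomorphisms $\Phi_*\SA_G^{\dR}\cong\SA_G^{\Betti}$ commuting with induction and, for general linear groups, with the Hall product.
\end{theorem}
\begin{proof}
Taking $H=L,P,G$ identifies the analytifications of the two induction diagrams over $\Phi$. Dualising complexes, external products and proper pushforwards are topological. It remains to see that the Gysin map of $q\colon\FM_P^\sharp\to\FM_L^\sharp$ depends only on the analytification of $q$.

Let $\Res$ be the Weil restriction along $\{0\}\to\BoA^1$. The Gysin map is defined in \cite{Kha19} from the deformation to the normal bundle
\[
\Res(\FM_P^\sharp)\times_{\Res(\FM_L^\sharp)}(\FM_L^\sharp\times\BoA^1).
\]
It is the specialisation to the fibre over $0$, followed by homotopy invariance for this vector bundle stack. Both operations only use the analytification of the deformation space. The functor $\Res$ is defined in the same way for derived analytic stacks, and there is a natural map $\Res(\FX)^{\mathrm{an}}\to\Res(\FX^{\mathrm{an}})$. We need it to be an isomorphism for our stacks. Both sides commute with fibre products, open covers and quotients by smooth groups. Our stacks are quotients of quasi-smooth derived schemes, which are locally open in fibre products of affine spaces. So we are reduced to $\FX=\BoA^1$. In that case both sides are the quotient of $\BoC^2$ by the action $w\cdot(z,t)=(z+tw,t)$ of the additive group.
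\end{proof}

\section{Limits of the comparison}
In this section $g\geq1$. Let $\mathrm{Jac}$ be the Jacobian of $C$ and $\mathrm{Jac}^\natural$ its universal vector extension.

\begin{proposition}\label{proposition:notequivalent}
The $\BoC$-linear triangulated categories $\SH^{\dR}$ and $\SH^{\Dol}$ are not equivalent.
\end{proposition}
\begin{proof}
In rank one, $\CV=\CO^g\oplus\CO[-1]$, and the second component of $a$ is the degree. Hence
\[
\FM_{\GL_1}^{\dR}\cong\mathrm{Jac}^\natural\times\Spec\BoC[\epsilon]\times\rmB\Gm,\qquad\deg\epsilon=-1.
\]
Since $\HO^*(\mathrm{Jac}^\natural,\CO)=\BoC$ \cite{Lau96}, the structure sheaf $\CF$ of this stack satisfies
\begin{equation}\label{eq:Ext}
\Ext^{-1}(\CF,\CF)=\BoC,\qquad\Ext^0(\CF,\CF)=\BoC,\qquad\Ext^1(\CF,\CF)=0.
\end{equation}
Suppose that some $\CF\in\SH^{\Dol}$ satisfies \eqref{eq:Ext}. It is indecomposable, so it lives in a single rank $r$. If $r=0$, it is a shift of $\BoC$ and has no $\Ext^{-1}$. So $r\geq1$.

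The scalar Higgs fields form a direct summand $\CO^g$ of $\CV$ and do not affect semistability. Thus $\FM_{\GL_r}^{\Dol}\cong\FN\times\BoA^1$ for some stack $\FN$. Let $z$ be the coordinate on the second factor and $\CF'\neq0$ the pushforward of $\CF$ to $\FN$. The Koszul resolution of the diagonal of $\BoA^1$ gives an exact sequence
\[
\Ext^0_\FN(\CF',\CF')\xrightarrow{[z,-]}\Ext^0_\FN(\CF',\CF')\to\Ext^1(\CF,\CF).
\]
Since $\Ext^0(\CF,\CF)=\BoC$, the function $z$ acts on $\CF$ by a scalar, and the first arrow vanishes. The identity of $\CF'$ then gives a nonzero element of $\Ext^1(\CF,\CF)$, a contradiction.
\end{proof}

\begin{proposition}\label{proposition:notBetti}
The stacks $\FM_{\GL_1}^{\Betti}$ and $\FM_{\GL_1}^{\Dol}$ have non-isomorphic Grothendieck groups of coherent sheaves and non-isomorphic Chow groups.
\end{proposition}
\begin{proof}
These groups only depend on the classical truncations, which are $\Gm^{2g}\times\rmB\Gm$ and $\mathrm{Jac}\times\BoA^g\times\rmB\Gm$. For the first, they agree with those of $\rmB\Gm$ and are countable. For the second, they surject onto the uncountable group $\operatorname{Pic}(\mathrm{Jac})$.
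\end{proof}

\appendix
\section{Non-zero degree}\label{section:degree}
Consider the central isogeny $G\to G'\coloneqq G_{\mathrm{ad}}\times G_{\mathrm{ab}}$, with finite kernel $F$. Let $\mu$ be a rational central cocharacter of $G$ whose image $\mu'$ in $G_{\mathrm{ab}}$ is integral, and fix a point $x\neq x_0$ of $C$. For $H\in\{G,P,L\}$, let $H'$ be the image of $H$ in $G'$. Put
\[
\FM_H^{\Hod}(\mu)\coloneqq\Bun_H\times_{\Bun_{H'}}\FM_{H'}^{\Hod},
\]
where $\Bun_H\to\Bun_{H'}$ is the \'etale morphism $E\mapsto E_{H'}\otimes\CO(x)^{-\mu'}$. For $H=G$, this is the stack of semistable $\lambda$-connections of slope $\mu$ with a simple pole at $x$ of residue $-\lambda\mu$. Its fibre over $0$ is the stack of semistable Higgs bundles of slope $\mu$.

\begin{proposition}
Theorems \ref{theorem:product} and \ref{theorem:PS} hold for $\FM_G^{\Hod}(\mu)$. The restriction maps of Theorems \ref{theorem:localising} and \ref{theorem:BM} for this stack are isomorphisms, and commute with induction and external products.
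\end{proposition}
\begin{proof}
Framed lifts to $G$ of a framed $G'$-bundle exist on an open and closed locus, where they form a torsor under the finite group $\HO^1(C,F)$. Hence $\FM_G^{\Hod}(\mu)=\BoR_G(\mu)/G$ for an equivariant finite \'etale morphism $\BoR_G(\mu)\to\BoR_{G'}$. Its good quotient exists and is finite over $\CM_{G'}^{\Hod}$, so it satisfies Theorem \ref{theorem:Simpson}(1) and (2). The Kodaira--Spencer class is pulled back from $\FM_{G'}^{\Hod}$. It therefore vanishes locally on the good quotient, and Proposition \ref{proposition:lift} holds. These are the only inputs of the proof of Theorem \ref{theorem:product}.

In the induction diagram, $p$ is a base change of its analogue for $G'$, because $G/P=G'/P'$. The morphism $q$ is quasi-smooth, because the maps $\FM_H^{\Hod}(\mu)\to\FM_{H'}^{\Hod}$ are \'etale. The proofs of Theorems \ref{theorem:PS}, \ref{theorem:localising} and \ref{theorem:BM} now apply unchanged.
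\end{proof}

\end{document}
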